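\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,mathtools,enumerate,cite}
\usepackage[left=2cm,right=2cm,top=2.3cm,bottom=2.3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\haus}{\mathscr{H}^2}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\per}{Per}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\lk}{lk}

\title[Minimizers for neo-Hookean elastomers]{On the nonexistence and existence of minimizers\\ for neo-Hookean elastomers}
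\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct an incompressible counterpart of the example of Conti and De Lellis (2003): a sequence of volume-preserving deformations in three dimensions, with identity boundary values and without cavities, along which condition (INV) is lost under weak convergence in $H^1$. We deduce that the neo-Hookean energy, incompressible or with any strictly convex volumetric term, has no minimizer in the standard admissible class for suitable smooth boundary data and a suitable continuous shear modulus. We then show that, for incompressible materials, compactness is restored by asking that deformations preserve the linking numbers of material loops. This condition is weakly closed and implies (INV). It yields minimizers of the incompressible neo-Hookean energy, with or without cavitation, and irreversible quasi-static evolutions for a penalized version of the model of Mora-Corral (2014).
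\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivation}
The basic model of rubber elasticity is the neo-Hookean one. It assigns to a deformation $y$ of a body $\Omega\subset\R^3$ the energy
\begin{equation}\label{eq:E}
\mathcal E_\mu(y)\coloneqq\int_\Omega\big(\mu|Dy|^2+H(\det Dy)\big)\,\d x ,
\end{equation}
where $2\mu>0$ is the shear modulus and $H\colon(0,+\infty)\to[0,+\infty]$ is convex. The classical incompressible material corresponds to $H(1)=0$ and $H=+\infty$ elsewhere.

Quadratic growth is too weak for the existence theory of Ball \cite{ball77}. Deformations of finite energy can open cavities \cite{ball82}, and lower semicontinuity fails if cavitation is left uncontrolled \cite{ballmurat}. Whether \eqref{eq:E} attains its infimum in a class that controls cavitation and excludes the interpenetration of matter is a long-standing question.

\subsection{State of the art}
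If the exponent $2$ is replaced by $p>2$, there are two established approaches. M\"uller and Spector \cite{ms} impose the topological condition (INV) and penalize the perimeter of the deformed body. Henao and Mora-Corral \cite{hmc10} control the defect $\mathcal S(y)$ in the divergence identities. Both notions make sense for $p=2$ \cite{cdl,hmc12}, but Conti and De Lellis \cite{cdl} found bi-Lipschitz maps whose weak limit in $H^1$ has a dipole singularity and violates (INV). Barchiesi, Henao, Mora-Corral, and Rodiac related this example to the dipoles of harmonic maps \cite{bcl}, proposed a relaxed energy \cite{bhmr23,bhmr24}, and exhibited a Lavrentiev gap when $H$ blows up slowly at zero \cite{bhmr26}. To our knowledge, no case of nonattainment has been established.

The known examples rely on strong compression. Dole\v{z}alov\'a, Hencl, and Mal\'y \cite{dhm} proved that weak limits of \emph{homeomorphisms} with fixed boundary values do satisfy (INV) when $H(t)\geq t^{-2}$, and that this exponent is sharp. Minimizers of compressible energies in weak closures of classes of homeomorphisms were then obtained in \cite{dhmo,kal,cdh}, with cavities allowed in \cite{cdh}. These results suggest that incompressibility might rule out dipoles. Bresciani and Lazzaroni \cite{bl} recently extended the quasi-static cavitation model of Mora-Corral \cite{mc} to incompressible materials. They had to exclude the neo-Hookean case, and they point out that no incompressible analogue of the example in \cite{cdl} is known.

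\subsection{Present contribution}
We show that such an example exists (Theorem~\ref{thm:dipole}). Hence no assumption on $H$ makes the standard class compact, and the theorem of \cite{dhm} does not extend from homeomorphisms to that class. The loss of compactness can be forced on minimizing sequences: for the incompressible material and for every strictly convex $H$, we find smooth data and a continuous modulus $\mu$ for which \eqref{eq:E} has no minimizer (Theorem~\ref{thm:non}).

The mechanism is the following. To form a dipole, a piece of the body must end up inside a bubble, while staying attached to the material outside. In \cite{cdl} it is attached through a point, which an incompressible material cannot afford. We attach it through a snowflake curve, which has zero area but positive capacity. The resulting maps have fibers containing loops, as do the monotone maps of Kangasniemi and Onninen \cite{ko}.

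In this construction, material filaments cross each other, and (INV) does not detect it. We therefore require that linking numbers of material loops be preserved. Linking numbers have served as a tool for Sobolev homeomorphisms and their limits \cite{hm,ho,bhz}. Here they define the admissible class, in the spirit of the planar no-crossing condition of De Philippis and Pratelli \cite{dpp}. Since curves lie below the critical dimension, the condition is weakly closed. The main point is that it implies (INV) for incompressible maps (Proposition~\ref{prop:link}); the proof borrows the use of capacity and of harmonic replacement from \cite{dhm}. This gives minimizers of the incompressible neo-Hookean energy (Theorem~\ref{thm:ex}) and quasi-static evolutions (Theorem~\ref{thm:qs}).

The results have two limitations. The modulus in Theorem~\ref{thm:non} is not constant, and we do not decide attainment in the standard class for a homogeneous body. Also, the constraint that cavities open only at flaw points is not weakly closed (Remark~\ref{rem:move}). In Theorem~\ref{thm:qs} it is replaced by a penalization modeled on \cite{bhmr24}, which we do not claim to be the exact relaxation.

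\subsection{Structure of the paper}
Section~\ref{sec:main} contains the setting and the statements. Section~\ref{sec:inv} collects some facts on inverse deformations. The negative results are proved in Section~\ref{sec:neg} and the positive ones in Section~\ref{sec:pos}. Two explicit constructions are deferred to Appendices~\ref{sec:aa} and~\ref{sec:ab}.

\subsection{Notation and conventions}
We write $|E|$, $1_E$, $\per(E)$, and $\partial^*E$ for the volume, characteristic function, perimeter, and reduced boundary of a set \cite{afp}. Sobolev maps are identified with their precise representatives. For a set $E$ of positive measure, $y(E)$ is the geometric image, that is, the image of the points of $E$ where $y$ is approximately differentiable. We recall that, if $\det Dy\neq0$ almost everywhere, then preimages of null sets are null. ``Almost every'' triangle or tetrahedron refers to the Lebesgue measure on the vertices. The constants $c,C>0$ may vary from line to line, and $a\approx b$ means $cb\leq a\leq Cb$.

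\section{Setting and main results}\label{sec:main}

\subsection{Admissible deformations}
Let $\Omega\subset\R^3$ be a bounded Lipschitz domain. Let $G$ be a compact set, possibly empty, which is disjoint from $\Omega$ and such that $\Omega'\coloneqq\R^3\setminus G$ is connected. Given an orientation-preserving bi-Lipschitz map $w\colon\R^3\to\R^3$, we set
\[
\mathcal X\coloneqq\big\{y\in H^1_{\rm loc}(\Omega';\R^3):\ y|_\Omega\in H^1\cap L^\infty,\quad y=w\ \text{a.e. in }\Omega'\setminus\Omega\big\}.
\]
Thus the body is bonded to a device $\Omega'\setminus\Omega$, while $G$ is empty space and $\partial\Omega\cap G$ is a free boundary. The pure displacement problem is the case $G=\emptyset$. The \emph{void} of $y$ is the bounded set $V_y\coloneqq\R^3\setminus y(\Omega')$, defined up to null sets.

Let $U\subset\subset\Omega'$ be a ball or a tetrahedron with $y|_{\partial U}\in H^1$. The degree $\deg(y,U,\cdot)\in BV(\R^3;\Z)$ is defined \cite{cdl} by
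\[
\int_{\R^3}\deg(y,U,\xi)\dive g(\xi)\,\d\xi=\int_{\partial U}g(y)\cdot(\cof Dy)\nu\,\d\haus\quad\text{for all }g\in C^1(\R^3;\R^3).
\]
If $y|_{\partial U}$ is continuous, it agrees with the Brouwer degree almost everywhere outside $y(\partial U)$.

\begin{definition}[Invertibility condition and cavities]
A map $y\in\mathcal X$ with $\det Dy>0$ almost everywhere satisfies {\rm(INV)} if, for all $a\in\Omega'$ and almost all $r<\dist(a,G)$, the number $\deg(y,B(a,r),y(x))$ is nonzero for almost all $x\in B(a,r)$ and zero for almost all $x\notin B(a,r)$. In that case, $E(y,a)$ is the essential intersection over $r$ of the sets $\{\deg(y,B(a,r),\cdot)\neq0\}$, and $C_y\coloneqq\{a:|E(y,a)|>0\}$ is the set of cavitation points.
\end{definition}

\begin{definition}[Regular deformations]
Let $G=\emptyset$. For $y\in\mathcal X$ almost everywhere injective, $\mathcal S(y)$ is the supremum of
\[
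\mathcal S(y,f)\coloneqq\int_{\R^3}\big(D_xf(x,y):\cof Dy+\dive_\xi f(x,y)\det Dy\big)\,\d x
\]
over $f\in C^\infty_{\rm c}(\R^3\times\R^3;\R^3)$ with $|f|\leq1$. We set
\[
\mathcal R\coloneqq\{y\in\mathcal X:\ y\text{ injective a.e.},\quad\det Dy>0\text{ a.e.},\quad\mathcal S(y)=0\}.
\]
\end{definition}

The equation $\mathcal S(y)=0$ expresses the divergence identities, and $\mathcal R$ is the standard class used in \cite{bhmr24,bhmr26,kal}. Its elements satisfy (INV) and have no cavities; cf.\ Lemma~\ref{lem:inverse}.

\begin{definition}[Linking condition]
A map $y\in\mathcal X$ satisfies {\rm(LINK)} if
\[
\lk(y|_{\partial Q},y|_{\partial Q'})=\lk(\partial Q,\partial Q')
\]
for almost every pair of solid triangles $Q,Q'\subset\Omega'$ such that $y(\partial Q)\cap y(\partial Q')=\emptyset$. We set
\[
\mathcal L\coloneqq\{y\in\mathcal X:\ y\text{ injective a.e.},\ \det Dy=1\text{ a.e. in }\Omega,\ y\text{ satisfies {\rm(LINK)}},\ \per(V_y)<+\infty\}.
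\]
\end{definition}

Here $\lk$ is the linking number, and we use that $y$ is absolutely continuous on almost every segment. Condition (LINK) holds whenever $y$ is a homeomorphism onto its image outside a closed countable set. Indeed, $\lk(\partial Q,\partial Q')$ is the intersection number of $Q$ with $\partial Q'$.

\subsection{Main results}
The first two theorems concern the standard class.

\begin{theorem}[Incompressible dipoles]\label{thm:dipole}
Let $G=\emptyset$ and $w=\id$. There are maps $y_n\in\mathcal R$ with $\det Dy_n=1$ almost everywhere, equal to the identity outside a fixed compact subset of $\Omega$, which converge weakly in $H^1(\Omega;\R^3)$ to a map that satisfies neither {\rm(INV)} nor the divergence identities.
\end{theorem}

\begin{theorem}[Nonexistence of minimizers]\label{thm:non}
Let $G=\emptyset$. There are a smooth convex domain $\Omega$ and a smooth diffeomorphism $w$, with $\det Dw=1$ in $\Omega$, having the following property. Let $H$ be either finite and strictly convex, or the incompressibility constraint. Then there is a continuous function $\mu\colon\overline\Omega\to(0,+\infty)$ such that $\mathcal E_\mu$ has no minimizer in $\mathcal R$.
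\end{theorem}

We return to general $\Omega$, $G$, and $w$. Let $\mathcal T$ be the space of compactly supported Lipschitz functions on $\R^3$ that vanish on $G$. Fix $\mu\in L^\infty(\Omega)$ with $\inf\mu>0$, a surface tension $\sigma>0$, and a weight $\kappa\in\mathcal T$ with $\kappa\geq0$ and $|D\kappa|\leq2\mu$ in $\Omega$; the choice $\kappa=0$ is allowed. Define
\[
\mathcal F_\kappa(y)\coloneqq\int_\Omega\mu|Dy|^2\,\d x+\sigma\per(V_y)+\mathcal H_\kappa(y),\qquad\mathcal H_\kappa(y)\coloneqq\sum_{a\in C_y}\kappa(a)\per(E(y,a)).
\]

\begin{theorem}[Compactness and existence of minimizers]\label{thm:ex}\leavevmode
\begin{enumerate}[\rm(i)]
\item Every $y\in\mathcal L$ satisfies {\rm(INV)}, and $C_y$ is countable. If $G=\emptyset$, then $\mathcal S(y)=\per(V_y)$.
\item The sublevel sets of $\mathcal F_\kappa$ in $\mathcal L$ are weakly compact in $H^1(\Omega;\R^3)$. Hence $\mathcal F_\kappa$ has a minimizer in $\mathcal L$ whenever $\mathcal L\neq\emptyset$.
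\item If $G=\emptyset$ and $\det Dw=1$ in $\Omega$, then $\mathcal L\subset\mathcal R$ and $\int_\Omega\mu|Dy|^2\,\d x$ has a minimizer in $\mathcal L$.
\end{enumerate}
\end{theorem}

For the evolution problem, let $G\neq\emptyset$, let $\mu$ be constant, and let $\lambda\colon\overline\Omega\to(0,+\infty)$ be continuous. Let $(t,x)\mapsto w_t(x)$ be of class $C^2$ on $[0,T]\times\R^3$, with each $w_t$ bi-Lipschitz and $\det Dw_t=1$. We write $\mathcal L_t$ for the class $\mathcal L$ with datum $w_t$, and $X_t\coloneqq\dot w_t\circ w_t^{-1}$. For a finite set $A\subset\overline\Omega$ of flaw points, we set
\[
\kappa_A\coloneqq2\mu\dist(\cdot,A\cup G),\qquad\mathcal F(y,A)\coloneqq\mathcal F_{\kappa_A}(y)+\sum_{a\in A}\lambda(a),
\]
where $\kappa_A$ is cut off far from $\Omega$. The term $\mathcal H_{\kappa_A}$ vanishes exactly when $C_y\subset A$, which is the constraint imposed in \cite{mc,bl}.

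\begin{theorem}[Existence of irreversible quasi-static evolutions]\label{thm:qs}
Call $(y,A)$ stable at time $t$ if $y\in\mathcal L_t$, $A$ is finite, and $\mathcal F(y,A)\leq\mathcal F(\widetilde y,\widetilde A)$ for all $\widetilde y\in\mathcal L_t$ and all finite $\widetilde A\supset A$. Every pair that is stable at time $0$ is the initial value of a map $t\mapsto(y_t,A_t)$ such that:
\begin{enumerate}[\rm(i)]
\item \emph{Irreversibility:} $A_s\subset A_t$ for $s<t$;
\item \emph{Minimality:} $(y_t,A_t)$ is stable at time $t$ for all $t\in[0,T]$;
\item \emph{Power balance:} $t\mapsto\mathcal F(y_t,A_t)$ is Lipschitz and, with $\dive^\tau$ the tangential divergence, its derivative is almost everywhere equal to
\[
2\mu\int_\Omega Dy_t:D(X_t\circ y_t)\,\d x+\sigma\int_{\partial^*V_{y_t}}\dive^\tau X_t\,\d\haus+\sum_{a\in C_{y_t}}\kappa_{A_t}(a)\int_{\partial^*E(y_t,a)}\dive^\tau X_t\,\d\haus .
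\]
\end{enumerate}
\end{theorem}

\section{The inverse of a deformation}\label{sec:inv}

We use the degree in integrated form. Let $y\in\mathcal X$ and $\varphi\in\mathcal T$. The measure $g\mapsto\int g(y)\cdot(\cof Dy)D\varphi\,\d x$ has compact support. It vanishes on curls, by Stokes' theorem and smooth approximation. Hence there is a unique compactly supported $u_\varphi\in BV(\R^3)$ with
\begin{equation}\label{eq:u}
\int_{\R^3}g\cdot\d Du_\varphi=\int_{\Omega'}g(y)\cdot(\cof Dy)D\varphi\,\d x,
\end{equation}
and $c\|u_\varphi\|_{L^{3/2}}\leq|Du_\varphi|(\R^3)\leq\int|Dy|^2|D\varphi|\,\d x$. By Fubini's theorem, for radial test functions and for averages of translates of a tetrahedron $\Delta$,
\begin{equation}\label{eq:layer}
u_{f(|\cdot-a|)}=-\int_0^\infty f'(r)\deg(y,B(a,r),\cdot)\,\d r,\qquad u_{\psi*1_\Delta}=\int\psi(h)\deg(y,\Delta+h,\cdot)\,\d h .
\end{equation}
The following lemma is close to results in \cite{ms,cdl,hmc12}. We give a direct proof of the form we need.

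\begin{lemma}[Generalized inverse]\label{lem:inverse}
Let $y\in\mathcal X$ satisfy $\det Dy\neq0$ almost everywhere and
\begin{equation}\label{eq:key}
u_\varphi\circ y=\varphi\quad\text{a.e. in }\Omega'\text{, for all }\varphi\in\mathcal T .
\end{equation}
\begin{enumerate}[\rm(i)]
\item The map $y$ is almost everywhere injective, has $\det Dy>0$ almost everywhere, and satisfies {\rm(INV)}. There is a measurable $v\colon\R^3\to\R^3$ with $u_\varphi=\varphi\circ v\in W^{1,1}(\R^3)$ for all $\varphi\in\mathcal T$.
\item If $\per(V_y)<+\infty$, then $C_y$ is countable, $\sum_{a\in C_y}\per(E(y,a))\leq\per(V_y)$, and $\mathcal H_\kappa(y)=|D(1_{V_y}u_\kappa)|(\R^3)$.
\item If $G=\emptyset$, then $\mathcal S(y)=\per(V_y)$.
\end{enumerate}
Moreover, every $y\in\mathcal R$ satisfies \eqref{eq:key} and $|V_y|=0$.
\end{lemma}

\begin{proof}
Write $V\coloneqq V_y$.

(i) Injectivity follows from \eqref{eq:key} applied to countably many functions that separate points. By the area formula, $Du_\varphi$ is absolutely continuous. It vanishes almost everywhere in $V$, and it equals $(\cof Dy)D\varphi/|\det Dy|$ at $y(x)$. The chain rule for approximate differentials, applied to \eqref{eq:key}, gives $D\varphi=\operatorname{sgn}(\det Dy)D\varphi$. Hence $\det Dy>0$.

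If $f\in W^{1,1}(\R^3)$ vanishes outside $V$ and $Df=0$ in $V$, then $Df=0$ almost everywhere, so $f=0$. Applying this to $(|u_\varphi|-\|\varphi\|_\infty)_+$ and then to $u_{\varphi\psi}-u_\varphi u_\psi$, we see that $\varphi\mapsto u_\varphi$ is a contractive algebra homomorphism into $L^\infty$. By separability, for almost every $\xi$ it defines a multiplicative linear functional $\varphi\mapsto u_\varphi(\xi)$ on $C_0(\Omega')$. This is either the evaluation at a point $v(\xi)\in\Omega'$, or zero. In the second case we let $v(\xi)$ be a fixed point of $G$. That case does not occur when $G=\emptyset$, because then $u_\varphi=\varphi\circ w^{-1}$ whenever $\varphi$ is constant near $\overline\Omega$. Now $v\circ y=\id$, and \eqref{eq:layer} gives $\deg(y,B(a,r),\cdot)=1_{B(a,r)}\circ v$ for almost all $r$. This proves (INV) and shows that $E(y,a)=\{v=a\}$.

(ii) On $V$, the map $v$ takes values in $\overline\Omega\cup G$, since $u_\varphi=\varphi\circ w^{-1}$ for $\varphi$ supported outside this set. Choose $\varphi_0\in\mathcal T$ positive on $\overline\Omega\setminus G$. The map $1_V\,(1,\varphi_0(v),\varphi_0(v)v)$ is the product of $1_V$ and a bounded Sobolev map whose gradient vanishes in $V$. It therefore belongs to $SBV$, has zero approximate gradient, and jumps only on $\partial^*V$. By \cite[Theorem~4.23]{afp}, it is piecewise constant. So $V$ is partitioned into $\{v\in G\}$ and countably many cavities, and their reduced boundaries partition $\partial^*V$ up to $\haus$-null sets. The claims follow.

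(iii) For every almost everywhere injective $y\in\mathcal X$ with $\det Dy>0$, the area formula gives
\begin{equation}\label{eq:S}
\mathcal S(y,\varphi(x)g(\xi))=\int_{\R^3}\big(1_{\R^3\setminus V}\,\varphi\circ y^{-1}-u_\varphi\big)\dive g\,\d\xi .
\end{equation}
By (i) and density, $\mathcal S(y,f)=-\int_V(\dive_\xi f)(v(\xi),\xi)\,\d\xi$. Taking $f$ independent of $x$ near $\overline\Omega$ gives $\per(V)\leq\mathcal S(y)$, and (ii) gives the converse.

Finally, if $y\in\mathcal R$, then the bracket in \eqref{eq:S} is constant and has compact support, so it vanishes. This yields \eqref{eq:key}, and then $\per(V)=0$ by (iii).
\end{proof}

\section{Proofs of Theorems \ref{thm:dipole} and \ref{thm:non}}\label{sec:neg}

Throughout this section, $G=\emptyset$.

\subsection{Two incompressible maps}
The construction uses two lemmas, proved in the appendices. Let $\T\coloneqq\R/\Z$. On $\T\times\R^2$ we use the coordinates $(t,p)$ and also $(t,\theta,s)$, where $p=\sqrt{2s}\,(\cos\theta,\sin\theta)$. The volume element is $\d t\,\d\theta\,\d s$. The first lemma says that the torus $\{s=0\}$ can be collapsed onto a curve with finite energy and no change of volume.

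\begin{lemma}[Collapse of a torus]\label{lem:snow}
There are $R>1$ and a $C^1$ map $\Psi\colon\T\times(\R^2\setminus\{0\})\to\T\times\R^2$ such that:
\begin{enumerate}[\rm(i)]
\item $\det D\Psi=1$, $\Psi=\id$ for $|p|\geq R$, and $\Psi$ is a bijection up to null sets;
\item as a function of $(t,\theta,s)$, the map $\Psi$ has square integrable derivatives on $\{0<s<R^2/2\}$, and it extends continuously to $\{s=0\}$ with values independent of $\theta$;
\item $\sup_{t,\theta}|\partial_t\Psi|\,|\partial_\theta\Psi|\to0$ as $s\to0$.
\end{enumerate}
\end{lemma}

The second lemma opens a point into a segment. The energy stays bounded even if cavities are subsequently opened at the two ends.

\begin{lemma}[Opening of a point]\label{lem:string}
For all small $\delta>0$ there is a locally bi-Lipschitz homeomorphism $\Phi_\delta\colon\R^3\setminus\{0\}\to\R^3\setminus[-e_3,e_3]$ with $\det D\Phi_\delta=1$, equal to the identity outside the $C\delta$-neighborhood of $[-4e_3,4e_3]$, and such that
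\[
\int_{B(0,5)}\Big(|D\Phi_\delta|^2+\sum_\pm\Big|D\frac{\Phi_\delta\pm e_3}{|\Phi_\delta\pm e_3|}\Big|^2\Big)\,\d x\leq C,
\]
with $C$ independent of $\delta$.
\end{lemma}

\begin{remark}\label{rem:move}
Let $y(x)\coloneqq(|x-e_3|^3+1)^{1/3}(x-e_3)/|x-e_3|$. The maps $y\circ\Phi_\delta$ are incompressible homeomorphisms outside their only cavitation point, the origin. They converge weakly to $y$, whose cavitation point is $e_3$. So the constraint $C_y\subset A$ is not weakly closed.
\end{remark}

\subsection{The construction}
We parametrize a manifold $M$ with two handles by $\Omega$, and then map $M$ onto Euclidean space by $\Psi$. Each handle gives rise to a dipole.

\begin{proposition}\label{prop:constr}
There are $\Omega$ and $w$ of the regularity stated in Theorem~\ref{thm:non}, a union $J\subset\Omega$ of two segments, a number $\ell>0$, and maps $y_n\in\mathcal R$, $y_\infty\in\mathcal X$ with the following properties. Set $Z_k\coloneqq\Omega\cap\{|x_3|<k\ell\}$ and $\Omega^-\coloneqq\Omega\cap\{x_3<-\ell\}$.
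\begin{enumerate}[\rm(i)]
\item We have $\det Dw=\det Dy_n=1$ in $\Omega$ and $y_n\rightharpoonup y_\infty$ in $H^1(\Omega;\R^3)$. Also, $y_n=y_\infty$ outside the $1/n$-neighborhood of $J$.
\item Every $y\in\mathcal R$ with $|y(\Omega^-)|\geq|\Omega^-|/2$ satisfies $\int_{Z_1}|Dy|^2\,\d x\geq\int_{Z_2}|Dy_\infty|^2\,\d x+2$.
\item We have $\mathcal S(y_\infty)>0$, and $y_\infty$ violates {\rm(INV)} on almost every small ball centered at a certain point of $J$.
\end{enumerate}
\end{proposition}

\begin{proof}
The proof has six steps.

\emph{Step 1: The manifold.} We describe $\R^3$ by the azimuthal angle $2\pi t$ and by $p=(\pi(x_1^2+x_2^2)-2R,\,x_3)$, which ranges in the half-plane $\{p_1\geq-2R\}$. The volume element is $\d t\,\d p$, so $\Psi$ becomes a volume-preserving map of $\R^3$.

Replace the point $p=0$ by the circle $\{s=0\}$. Glue this circle to itself as one glues opposite sides of a square:
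\[
\theta\sim\pi-\theta\quad\text{for }|\theta|\leq\pi/4,\qquad\theta\sim-\theta\quad\text{for }|\theta-\pi/2|\leq\pi/4 .
\]
The result is an oriented surface $\Sigma$. Near the glued circle, the metric $\d\theta^2+\d s^2$ is flat, except for one cone point of angle $4\pi$. In polar coordinates at that point, $(\rho,\vartheta)\mapsto(\sqrt2\rho,\vartheta/2)$ is a bi-Lipschitz area-preserving chart. Thus $\Sigma$ is a smooth surface with a smooth area form.

Rotating $\Sigma$ about the axis $\{p_1=-2R\}$ gives a smooth manifold $M$ with a smooth volume form. Apart from the null set $\{s=0\}$, it coincides with $\R^3\setminus\{p=0\}$. Fix a Riemannian metric on $M$ that is Euclidean for $|p|\geq R$. By Lemma~\ref{lem:snow}(ii), $\Psi$ is continuous on $M$ and belongs to $H^1_{\rm loc}(M;\R^3)$. Moreover,
\begin{equation}\label{eq:stokes}
\int_M\big(\d\psi\wedge\Psi^*\omega+\psi\,\Psi^*\d\omega\big)=0
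\end{equation}
for every compactly supported Lipschitz $\psi\colon M\to\R$ and every smooth $2$-form $\omega$ on $\R^3$. This follows from Stokes' theorem on $\{s>\varepsilon\}$, since the boundary term tends to zero by Lemma~\ref{lem:snow}(iii).

\emph{Step 2: Cutting the manifold.} Let $L\gg R$, to be fixed in Step~5. Let $O\subset\R^3$ be a smooth bounded convex domain of revolution that coincides with $\{p_1<3R\}$ for $-3R\leq p_2\leq L+R$, and whose lower cap does not depend on $L$. Consider three arcs:
\begin{itemize}
\item the polygonal line $\alpha_1$ through $(-2R,0)$, $(2R,0)$, $(2R,L)$, $(-2R,L)$;
\item the polygonal line $\alpha_2$ through $(-2R,-2R)$, $(0,-2R)$, $(0,2R)$, $(-2R,2R)$;
\item the union $\alpha_3$ of the rays $\theta=9\pi/8$ and $\theta=-\pi/8$, from the axis to $\partial O$.
\end{itemize}
We round off the corners of $\alpha_1$ and $\alpha_2$. In $\Sigma$, the three arcs are smooth and pairwise disjoint, because they cross the glued circle at different points. They generate two spheres $S_1,S_2$ and a disc $D$ in $M$. Let $\widehat M$ be the compact region bounded by $\partial O$ in $M$, cut open along $S_1$ and $S_2$.

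The arcs divide the meridian section of $O$ into six sectors, each a topological disc. The sectors with angles $(-\pi/8,0)$ and $(\pi,9\pi/8)$ are glued along one edge and form a polygon. Its sides are $\alpha_3$, a copy of $\alpha_1$, and the upper part of $\partial O$, with a piece of the axis on either side of $\alpha_1$. The other four sectors are glued cyclically around the cone point and also form a polygon. Its sides are $\alpha_3$, copies of $\alpha_2,\alpha_1,\alpha_2$, and the lower part of $\partial O$, in this order and separated by four pieces of the axis. Therefore $D$ splits $\widehat M$ into a ball with one hole, $M^+$, and a ball with three holes, $M^-$. Both have volume at least $cL$.

\emph{Step 3: The reference configuration.} Let $\mathbb D$ be the closed unit disc. Parametrize a collar of $D$ in $\widehat M$ by a neighborhood of $\mathbb D\times[-2\ell,2\ell]$ in $\mathbb D\times\R$, with $\ell\leq1/20$, the upper half going to $M^+$. After reparametrizing its fibers, we may assume that this collar preserves volume and orientation. It does not depend on $L$.

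Let $\Omega$ be a smooth convex domain that coincides with the unit cylinder for $|x_3|\leq1$ and satisfies $|\Omega\cap\{\pm x_3>0\}|=|M^\pm|$. Set
\[
P_1^\pm\coloneqq(0,0,\pm3\ell),\qquad P_2^\pm\coloneqq(1/2,0,-10\ell\pm\ell).
\]
Let $\widehat\Omega$ be $\overline\Omega$ with each of these points $P$ replaced by a sphere, using the coordinates $(x-P)/|x-P|$ and $|x-P|^3$. In these coordinates the Lebesgue measure is a smooth volume form up to the boundary.

By Step~2, the collar extends to a diffeomorphism $\Theta\colon\widehat\Omega\to\widehat M$ that takes the spheres at $P_i^\pm$ to the two copies of $S_i$. The difference of the two volume forms vanishes near $\overline{Z_2}$ and has integral zero on each side of it. It thus has a primitive that vanishes near $\overline{Z_2}$ and whose pull-back to the boundary is zero. By Moser's method \cite{moser,banyaga}, we may then assume that $\Theta$ preserves volume.

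The diffeomorphism $\Theta|_{\partial\Omega}\colon\partial\Omega\to\partial O$ extends to a diffeomorphism $w\colon\overline\Omega\to\overline O$ \cite{smale}. Since $|\Omega|=|O|$, we can take $w$ volume preserving \cite{banyaga}. We extend it to a diffeomorphism of $\R^3$ that is the identity far away.

\emph{Step 4: The sequence.} Let $m_i$ be the midpoint of $I_i\coloneqq[P_i^-,P_i^+]$, and let $J$ be the union of the two segments dilated by the factor $4$ about their midpoints. Placing a rescaled copy of the map of Lemma~\ref{lem:string} around each segment, we obtain a homeomorphism $\Phi_\delta\colon\Omega\setminus\{m_1,m_2\}\to\Omega\setminus(I_1\cup I_2)$. As a map into $M$, $\Theta$ is a Lipschitz function of $x$ and of the four directions $(x-P)/|x-P|$. Hence $\Theta_\delta\coloneqq\Theta\circ\Phi_\delta$ satisfies $\sup_\delta\int_\Omega|D\Theta_\delta|^2\,\d x<+\infty$.

To compose with $\Psi$, we average over small perturbations. Choose smooth divergence-free fields $Y_1,\dots,Y_k$ on $M$, supported in $\{|p|<2R\}$, which span the tangent space at every point of $\{|p|\leq3R/2\}$. Let $T_\tau$ be the time-one flow of $\sum_i\tau_iY_i$. For $\tau_0$ small, $\tau\mapsto T_\tau(m)$ is a submersion on $\{|\tau|\leq\tau_0\}$, uniformly for $m\in\{|p|\leq3R/2\}$. For all other $m$, the point $T_\tau(m)$ stays in the region where $\Psi=\id$. Consequently $\sup_m\int_{|\tau|<\tau_0}|D\Psi|^2(T_\tau(m))\,\d\tau<+\infty$, and
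\[
\sup_\delta\int_{|\tau|<\tau_0}\int_\Omega|D\Psi|^2(T_\tau\circ\Theta_\delta)\,|D\Theta_\delta|^2\,\d x\,\d\tau<+\infty .
\]
By Fatou's lemma, the inner integral stays bounded for some $\tau$ along some sequence $\delta_n\to0$. Set
\[
y_n\coloneqq\Psi\circ T_\tau\circ\Theta_{\delta_n},\qquad y_\infty\coloneqq\Psi\circ T_\tau\circ\Theta
\]
in $\Omega$, and extend these maps by $w$. They are bijections from $\Omega$ to $O$ up to null sets, with Jacobian $1$. The maps $y_n$ are bounded in $H^1$, the points $m_i$ being removable. Passing to a subsequence, we obtain (i), once we check that $\mathcal S(y_n)=0$.

Let $\varphi\in\mathcal T$ be constant near each $m_i$. Then $\varphi\circ\Phi_{\delta_n}^{-1}$ is constant near $I_i$, so it takes the \emph{same} value near $P_i^+$ and near $P_i^-$. Hence $\varphi\circ(T_\tau\circ\Theta_{\delta_n})^{-1}$, continued by $\varphi\circ w^{-1}$ outside $O$, extends to a Lipschitz function $\psi$ on $M$. Changing variables in \eqref{eq:stokes} gives $\mathcal S(y_n,\varphi g)=0$ for all smooth $g$. Every $\varphi\in\mathcal T$ is a uniform limit of such functions, with gradients converging boundedly almost everywhere. Thus $y_n\in\mathcal R$.

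\emph{Step 5: Proof of (ii).} Neither the collar nor the fields $Y_i$ depend on $L$. Therefore $\int_{Z_2}|Dy_\infty|^2\,\d x\leq C_0$, with $C_0$ independent of $L$.

Let $y\in\mathcal R$. Take $\varphi\in\mathcal T$ which, on $\overline\Omega$, equals $1$ for $x_3\leq-\ell$, vanishes for $x_3\geq\ell$, and is affine in between. By Lemma~\ref{lem:inverse}, $u_\varphi\in W^{1,1}(\R^3)$ equals $1$ on $y(\Omega^-)\subset O$ and $\varphi\circ w^{-1}$ outside $O$. Its trace on $\partial O$ vanishes above the collar, so the integral of the trace is bounded independently of $L$. The Sobolev inequality for $1_Ou_\varphi$ and \eqref{eq:u} give
\[
|y(\Omega^-)|^{2/3}\leq C\Big(\int_O|Du_\varphi|\,\d\xi+\int_{\partial O}u_\varphi\,\d\haus\Big)\leq C_1\Big(\int_{Z_1}|Dy|^2\,\d x+1\Big),
\]
with $C_1$ independent of $L$. As $|\Omega^-|\geq cL$, we can fix $L$ with $(|\Omega^-|/2)^{2/3}\geq C_1(C_0+3)$. This proves (ii).

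\emph{Step 6: Proof of (iii).} Since $|y_\infty(\Omega^-)|=|\Omega^-|$, property (ii) shows that $y_\infty\notin\mathcal R$, that is, $\mathcal S(y_\infty)>0$. The argument of Step~4 gives $\mathcal S(y_\infty,\varphi g)=0$ whenever $\varphi$ vanishes at the four points $P_i^\pm$. By \eqref{eq:S} and linearity, the functions $u_\varphi$ associated with $y_\infty$ satisfy
\[
u_\varphi=\varphi\circ y_\infty^{-1}+\sum_P\varphi(P)\,d_P
\]
for certain functions $d_P$, which are not all zero. If $d_P\neq0$, then \eqref{eq:layer} yields $\deg(y_\infty,B(P,r),\cdot)=1_{y_\infty(B(P,r))}+d_P$ for almost all small $r$. Since $y_\infty$ is onto and $|y_\infty(B(P,r))|\to0$, this degree is nonzero at $y_\infty(x)$ for a set of points $x\notin B(P,r)$ of positive measure.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dipole}]
Composition with the diffeomorphism $w^{-1}$ preserves both (INV) and the divergence identities, as well as their failure. So it suffices to take $w^{-1}\circ y_n$ and conjugate it by a similarity that maps the domain of Proposition~\ref{prop:constr} compactly into the given one.
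\end{proof}

\subsection{Nonattainment}
We lower the modulus in smaller and smaller neighborhoods of $J$, so that a minimizer would have to store a fixed amount of energy in each of them.

\begin{proof}[Proof of Theorem~\ref{thm:non}]
Take the data of Proposition~\ref{prop:constr}. By Lemma~\ref{lem:inverse}, $\int_\Omega\det Dy\,\d x=|\Omega|$ for all $y\in\mathcal R$. After subtracting an affine function from $H$, we may thus assume that $H(1)=0$ and $H>0$ elsewhere.

\emph{Step 1: A gap.} If $y\in\mathcal R$ and $|y(\Omega^-)|<|\Omega^-|/2$, then $\int_\Omega H(\det Dy)\,\d x\geq|\Omega^-|H(1/2)>0$ by Jensen's inequality. Otherwise Proposition~\ref{prop:constr}(ii) applies. Choose a continuous $\nu\colon\overline\Omega\to(0,1]$ with $\nu=1$ on $Z_1$ and $\int_{\Omega\setminus Z_2}\nu|Dy_\infty|^2\,\d x\leq1$. For $\mu_0\coloneqq\varepsilon\nu$ with $\varepsilon$ small, we get
\begin{equation}\label{eq:gap}
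\int_\Omega\mu_0|Dy_\infty|^2\,\d x<\inf_{\mathcal R}\mathcal E_{\mu_0}.
\end{equation}

\emph{Step 2: Lowering the modulus near $J$.} Let $\zeta_r\coloneqq\min\{1,(2-\dist(\cdot,J)/r)_+\}$. For a continuous $f\colon\overline\Omega\to[0,1]$ and $0\leq t\leq1-\max f$, set
\[
m(f)\coloneqq\inf_{\mathcal R}\mathcal E_{\mu_0(1-f)},\qquad m(f,t)\coloneqq\lim_{r\to0}m(f+t\zeta_r).
\]
The function $m$ is finite, concave, and nonincreasing. So the limit exists and is concave in $t$. For $r'\leq r$ we have $(t+t')\zeta_{r'}\leq t\zeta_r+t'\zeta_{r'}\leq(t+t')\zeta_r$, whence
\begin{equation}\label{eq:split}
\lim_{r\to0}m(f+t\zeta_r,t')=m(f,t+t').
\end{equation}
Testing with $y_n$ gives $m(0,t)\leq\int_\Omega\mu_0|Dy_\infty|^2\,\d x+C(1-t)$. By \eqref{eq:gap}, there are $t_0\in(0,1)$ and $\gamma>0$ such that $m(0)-m(0,t_0)>\gamma t_0$.

Set $t_k\coloneqq2^{-k}t_0$ and $f_0\coloneqq0$. We choose inductively radii $r_k\searrow0$ such that $f_k\coloneqq f_{k-1}+t_k\zeta_{r_k}$ satisfies
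\begin{equation}\label{eq:ind}
m(f_k)-m(f_k,t_k)>\gamma t_k .
\end{equation}
Indeed, \eqref{eq:ind} and concavity give $m(f_k,t_{k+1})-m(f_k,2t_{k+1})>\gamma t_{k+1}$. By \eqref{eq:split}, this implies \eqref{eq:ind} for $k+1$ as soon as $r_{k+1}$ is small.

\emph{Step 3: Conclusion.} The uniform limit $f$ of $(f_k)$ is continuous and $f\leq t_0<1$. Let $\mu\coloneqq\mu_0(1-f)$. For $n>k$ we have
\[
(t_k-t_n)\zeta_{r_n}\leq f-f_k\leq t_k\zeta_{r_{k+1}} .
\]
The first inequality gives $m(f)\leq m(f_k,t_k-t_n)$. Hence $m(f)\leq m(f_k,t_k)$, since the concave function $m(f_k,\cdot)$ is continuous at the interior point $t_k$. If $y\in\mathcal R$ minimizes $\mathcal E_\mu$, then the second inequality gives
\[
m(f_k)\leq m(f)+\int_\Omega\mu_0(f-f_k)|Dy|^2\,\d x\leq m(f_k,t_k)+t_k\int_\Omega\mu_0\zeta_{r_{k+1}}|Dy|^2\,\d x .
\]
By \eqref{eq:ind}, the last integral exceeds $\gamma$ for every $k$. This is impossible, because $|J|=0$.
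\end{proof}

\section{Proofs of Theorems \ref{thm:ex} and \ref{thm:qs}}\label{sec:pos}

\subsection{From linking numbers to the degree}
The next result assumes neither injectivity nor a sign for the Jacobian, so it can be applied to weak limits.

\begin{proposition}[(LINK) implies (INV)]\label{prop:link}
Let $y\in\mathcal X$ satisfy {\rm(LINK)} and
\begin{equation}\label{eq:vol}
|y^{-1}(E)|\leq C|E|\quad\text{for all Borel sets }E\subset\R^3 .
\end{equation}
Then $\det Dy\neq0$ almost everywhere and \eqref{eq:key} holds.
\end{proposition}

\begin{proof}
The geometric image of $\{\det Dy=0\}$ is null, so this set is null by \eqref{eq:vol}. We claim that, for almost every tetrahedron $\Delta\subset\Omega'$,
\begin{equation}\label{eq:tetra}
\deg(y,\Delta,y(x))=1_\Delta(x)\quad\text{for almost all }x\in\Omega'.
\end{equation}
By \eqref{eq:layer}, this gives \eqref{eq:key} for $\varphi=\psi*1_\Delta/|\Delta|$, with $\psi\in C^\infty_{\rm c}(\Omega')$ and almost every small $\Delta$ near the origin. The general case follows by approximation, using \eqref{eq:vol} and the bound after \eqref{eq:u}. We prove \eqref{eq:tetra} in four steps.

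\emph{Step 1: Generic curves have disjoint images.} Let $\Gamma\subset\R^3$ be a compact curve of finite length, and fix $x\in\Omega'$. We show that $y([x,p]\setminus\{x\})$ misses $\Gamma$ for almost all $p$ with $[x,p]\subset\Omega'$. The curve has zero $2$-capacity \cite[Section~4.7]{eg}. So there are $f_k\in C^\infty_{\rm c}(\R^3)$ with $f_k=1$ on $\Gamma$ and $\sum_k\|f_k\|_{H^1}<+\infty$. By \eqref{eq:vol} and H\"older's inequality, $\sum_k\|f_k\circ y\|_{W^{1,1}(U)}<+\infty$ for each $U\subset\subset\Omega'$. Integrating in polar coordinates, we see that $f_k\circ y\to0$ locally uniformly on almost every such segment, away from $x$. This proves the assertion. In particular, $y(\partial Q)\cap y(\partial Q')=\emptyset$ for almost every pair of triangles.

\emph{Step 2: A continuous replacement.} Divide each face of $\Delta$ into $4^k$ congruent triangles $Q$, and let $\ell_Q$ be the length of the curve $y|_{\partial Q}$. Let $\Delta$ range over a compact set of nondegenerate tetrahedra in $\Omega'$. The Cauchy--Schwarz inequality and integration over translations give
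\[
\int\sum_Q\Big(\int_{\partial Q}g\,\d\mathscr H^1\Big)^2\,\d\Delta\leq C\|g\|^2_{L^2}
\]
for $g\geq0$, uniformly in $k$. For every $N$, applying this to $g=|Dy|1_{\{|Dy|>N\}}$, we obtain
\[
\Big\|\Big(\sum_Q\ell_Q^3\Big)^{1/3}\Big\|_{L^2(\d\Delta)}\leq CN2^{-k/3}+C\|g\|_{L^2}.
\]
So the left-hand side tends to zero. Along a subsequence, $\sum_k\sum_Q\ell_Q^3<+\infty$ for almost every $\Delta$. Fix such a $\Delta$.

Define $y_k\colon\partial\Delta\to\R^3$ on each $Q$ as the harmonic extension of $y|_{\partial Q}$. It is continuous, and $y_k(Q)$ has diameter at most $\ell_Q$ by the maximum principle. Its Dirichlet integral does not exceed that of $y|_{\partial\Delta}$, and $y_k\to y$ in $L^2$ by Poincar\'e's inequality. Hence $y_k\to y$ strongly in $H^1(\partial\Delta)$. The functions $\deg(y_k,\Delta,\cdot)$ are then bounded in $BV$ and converge to $\deg(y,\Delta,\cdot)$ in $L^1$.

Pass to a further subsequence. Using \eqref{eq:vol} and the Borel--Cantelli lemma, we may assume that $y_k\to y$ at $\haus$-almost every point of $\partial\Delta$, and that almost every $x$ satisfies, for each $\Lambda>0$ and all large $k$,
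\begin{equation}\label{eq:far}
\deg(y_k,\Delta,y(x))=\deg(y,\Delta,y(x)),\qquad\dist(y(x),y_k(Q))>\Lambda\ell_Q\quad\text{for all }Q .
\end{equation}

\emph{Step 3: Two paths.} Fix a ball $B\subset\subset\Omega'$. For $x,x',p,p'\in B$, let
\[
\gamma\coloneqq[x,p]\cup[p,x'],\qquad\gamma'\coloneqq[x,p']\cup[p',x'] .
\]
The vertices of each $Q$ are a surjective linear function of those of $\Delta$. By Step~1 and Fubini's theorem, almost every choice of $(\Delta,x,x',p,p')$ therefore has the following properties.
\begin{enumerate}[(a)]
\item For every $Q$ of every generation, the triangles $xpx'$ and $xp'x'$ have boundary images disjoint from $y(\partial Q)$, and their linking numbers with $\partial Q$ are preserved.
\item We have $y(x)\neq y(x')$, the set $y(\gamma\setminus\{x,x'\})$ misses $y(\gamma')$, and $y(\gamma'\setminus\{x,x'\})$ misses $y(\gamma)$.
\item The curves $y|_\gamma$ and $y|_{\gamma'}$ leave $y(x)$ with the linearly independent velocities $Dy(x)(p-x)$ and $Dy(x)(p'-x)$, and similarly at $x'$.
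\item The paths cross $\partial\Delta$ at finitely many distinct points $z$, none on an edge of any $Q$, and $y_k(z)\to y(z)$ at each of them.
\item Both $x$ and $x'$ satisfy \eqref{eq:far}.
\end{enumerate}
By (b), (c), and compactness, there is $\Lambda$ such that
\begin{equation}\label{eq:angle}
\dist(\xi,\{y(x),y(x')\})\leq\Lambda|\xi-\xi'|\quad\text{for all }\xi\in y(\gamma),\ \xi'\in y(\gamma').
\end{equation}
Say that $Q$ \emph{sees} $\gamma$ if $Q$ meets $\gamma$ or $y_k(Q)$ meets $y(\gamma)$, and likewise for $\gamma'$. For large $k$, no $Q$ sees both paths. Indeed, $y_k(Q)$ cannot meet both images, by \eqref{eq:far} and \eqref{eq:angle}. Next, $Q$ cannot meet both paths, by (d). Finally, if $Q$ contains a crossing point $z\in\gamma$, then $y_k(Q)$ shrinks to the point $y(z)\notin y(\gamma')$; the same holds with the paths exchanged.

\emph{Step 4: Counting intersections.} Let $\iota$ denote the intersection number of a parametrized surface and a path. It is defined when the boundary of each misses the other, and for a closed path it is the linking number with the boundary of the surface. By (a) and \eqref{eq:far}, for large $k$,
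\[
\iota(y_k|_Q,y|_\gamma)-\iota(y_k|_Q,y|_{\gamma'})=\iota(Q,\gamma)-\iota(Q,\gamma').
\]
If $Q$ sees $\gamma$, both terms with $\gamma'$ vanish. Otherwise, both terms with $\gamma$ vanish. In either case $\iota(y_k|_Q,y|_\gamma)=\iota(Q,\gamma)$. Summing over $Q$ and using \eqref{eq:far}, we find
\[
\deg(y,\Delta,y(x))-\deg(y,\Delta,y(x'))=1_\Delta(x)-1_\Delta(x').
\]
So $\deg(y,\Delta,y(\cdot))-1_\Delta$ is almost everywhere constant in $B$, hence in the connected set $\Omega'$. It vanishes far away, where $y=w$. This proves \eqref{eq:tetra}.
\end{proof}

\subsection{Compactness and lower semicontinuity}

\begin{proof}[Proof of Theorem~\ref{thm:ex}]
Elements of $\mathcal L$ satisfy \eqref{eq:vol}, so (i) follows from Proposition~\ref{prop:link} and Lemma~\ref{lem:inverse}. In the situation of (iii), we have $w\in\mathcal L$, and $|V_y|=|w(\Omega)|-|\Omega|=0$ for all $y\in\mathcal L$. Thus (iii) follows from (i) and (ii). To prove (ii), let $y_n\in\mathcal L$ with $\mathcal F_\kappa(y_n)$ bounded. We do not relabel subsequences.

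\emph{Step 1: Compactness.} Set $\Xi\coloneqq w(\Omega\cup G)$ and $V_n\coloneqq V_{y_n}$. By injectivity, $y_n(\Omega)=\Xi\setminus V_n$ up to null sets. We may therefore assume that $y_n\to y\in\mathcal X$ weakly in $H^1(\Omega)$ and almost everywhere, that $1_{V_n}\to1_V$ in $L^1$, and that each term of the energy converges. Note that $\per(V)\leq\lim\per(V_n)$. The push-forward of the Lebesgue measure on $\Omega$ under $y_n$ has density $1_{\Xi\setminus V_n}$. Hence the one under $y$ has density $1_{\Xi\setminus V}$, and $y$ satisfies \eqref{eq:vol}.

By Fubini's theorem and Fatou's lemma, for almost every pair of triangles a subsequence converges to $y$ weakly in $H^1(\partial Q\cup\partial Q')$, hence uniformly. Linking numbers of disjoint curves are stable under uniform convergence, so $y$ satisfies (LINK). By Proposition~\ref{prop:link} and Lemma~\ref{lem:inverse}, $y$ is almost everywhere injective with $\det Dy>0$. The density above then equals $1/\det Dy(x)$ at $y(x)$. It follows that $\det Dy=1$ in $\Omega$ and $V_y=V$. Thus $y\in\mathcal L$.

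\emph{Step 2: Lower semicontinuity.} Let $u_n$ and $u$ be the functions $u_\kappa$ associated with $y_n$ and $y$. By \eqref{eq:u}, we may assume that $u_n\to\bar u$ boundedly in $L^1$. For continuous $g$ we have
\[
\int_{\R^3\setminus V_n}u_n\,g\,\d\xi=\int_{\Omega'}\kappa\,g(y_n)\det Dy\,\d x .
\]
Passing to the limit shows that $\bar u=u$ outside $V$. Hence $1_Vu=1_V\bar u+(u-\bar u)$, and Lemma~\ref{lem:inverse}(ii) gives
\begin{equation}\label{eq:lsc}
\mathcal H_\kappa(y)\leq\lim_n\mathcal H_\kappa(y_n)+|D(\bar u-u)|(\R^3).
\end{equation}
Let $F_n\coloneqq Dy_n-Dy\rightharpoonup0$. The matrix $\cof Dy_n-\cof Dy-\cof F_n$ is bilinear in $(Dy,F_n)$. So \eqref{eq:u} yields, for $g\in C^1_{\rm c}(\R^3;\R^3)$ with $|g|\leq1$,
\[
\int g\cdot\d D(\bar u-u)=\lim_n\int_\Omega g(y_n)\cdot(\cof F_n)D\kappa\,\d x\leq\lim_n\int_\Omega\mu|F_n|^2\,\d x=\lim_n\int_\Omega\mu\big(|Dy_n|^2-|Dy|^2\big)\,\d x .
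\]
We used that $|D\kappa|\leq2\mu$ and that the operator norm of $\cof F$ is at most $|F|^2/2$. Together with \eqref{eq:lsc}, this gives $\mathcal F_\kappa(y)\leq\lim_n\mathcal F_\kappa(y_n)$.
\end{proof}

\subsection{Quasi-static evolutions}

\begin{proof}[Proof of Theorem~\ref{thm:qs}]
As in \cite{mc,bl}, we write $y=w_t\circ z$, with $z$ in the class $\widehat{\mathcal L}$ corresponding to $w=\id$. This is a bijection onto $\mathcal L_t$, and it satisfies $V_y=w_t(V_z)$ and $E(y,a)=w_t(E(z,a))$. Let $\mathcal A$ be the compact metric space of all compact subsets of $\overline\Omega$ with the Hausdorff distance, $\emptyset$ being isolated. We give $\widehat{\mathcal L}$ the weak topology and define, on $[0,T]\times\widehat{\mathcal L}\times\mathcal A$,
\[
\mathcal G(t,z,A)\coloneqq\mathcal F_{\kappa_A}(w_t\circ z),\qquad\mathcal D(A,\widetilde A)\coloneqq\begin{cases}\sum_{a\in\widetilde A\setminus A}\lambda(a)&\text{if }A\subset\widetilde A,\\+\infty&\text{otherwise.}\end{cases}
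\]
By \cite[Theorem~2.1.6 and Corollary~2.1.19]{mr}, an energetic solution starts from every stable state provided the following four conditions hold.

(a) \emph{$\mathcal D$ is a lower semicontinuous quasi-distance.} Only semicontinuity needs a comment. If $A_n\to A$ and $\widetilde A_n\to\widetilde A$, then any finitely many points of $\widetilde A\setminus A$ are limits of distinct points of $\widetilde A_n\setminus A_n$, and $\lambda$ is continuous.

(b) \emph{The sublevel sets of $\mathcal G(t,\cdot)$ are compact and metrizable.} This follows from Theorem~\ref{thm:ex}(ii), from the continuity of $A\mapsto\kappa_A$ in the uniform norm, and from the bound
\begin{equation}\label{eq:kA}
|\mathcal H_{\kappa_A}(y)-\mathcal H_{\kappa_{A'}}(y)|\leq\|\kappa_A-\kappa_{A'}\|_\infty\per(V_y).
\end{equation}

(c) \emph{We have $|\partial_t\mathcal G|\leq C\mathcal G$, and $\partial_t\mathcal G$ is continuous in $t$, uniformly on sublevel sets.} Indeed, $\mathcal G$ is the integral of $\mu|Dw_t(z)Dz|^2$ over $\Omega$, plus the integral of $|(\cof Dw_t)\nu|$ over $\partial^*V_z$ with a nonnegative weight independent of $t$. Here $Dw_t$ is invertible, of class $C^1$, and evaluated on a fixed bounded set.

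(d) \emph{Mutual recovery sequences exist.} Let $t_n\to t$ and $A_n\to A$, and let $(\widetilde z,\widetilde A)$ satisfy $\mathcal D(A,\widetilde A)<+\infty$. Then $\widetilde A_n\coloneqq A_n\cup(\widetilde A\setminus A)$ is compact and converges to $\widetilde A$. Moreover, $\mathcal D(A_n,\widetilde A_n)\leq\mathcal D(A,\widetilde A)$, and $\mathcal G(t_n,\widetilde z,\widetilde A_n)\to\mathcal G(t,\widetilde z,\widetilde A)$ by \eqref{eq:kA}.

Let $(z_t,A_t)$ be the energetic solution, and set $y_t\coloneqq w_t\circ z_t$. Its dissipation is finite, so the sets $A_t$ are finite and increasing. Its global stability is (ii). Its energy balance reads
\[
\mathcal F(y_t,A_t)=\mathcal F(y_0,A_0)+\int_0^t\partial_t\mathcal G(s,z_s,A_s)\,\d s .
\]
The integrand is bounded by (c) and Gronwall's inequality. The first-variation formula for the area identifies it with the expression in (iii).
\end{proof}

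\appendix

\section{Collapse of a torus onto a snowflake}\label{sec:aa}

We extend a Koch curve to space in the manner of Beurling and Ahlfors \cite{ba}, and then correct the Jacobian.

\begin{proof}[Proof of Lemma~\ref{lem:snow}]
We identify $(t,p)$ with $(t+ip_1,p_2)\in(\mathbb C/\Z)\times\R$.

\emph{Step 1: The curve.} Let $\vartheta>0$ be small. Set $\Lambda\coloneqq2/(1+\cos\vartheta)$ and $\beta\coloneqq\log_4\Lambda\in(0,1/3)$. Let $b$ be the $1$-periodic function with values $\Lambda$, $\Lambda e^{i\vartheta}$, $\Lambda e^{-i\vartheta}$, $\Lambda$ on the four quarters of $[0,1)$. It has mean value $1$. Define
\[
\gamma_k(t)\coloneqq\int_0^t\prod_{j=0}^{k-1}b(4^j\tau)\,\d\tau .
\]
On each interval of the grid $4^{-k}\Z$, the derivative $\gamma_k'$ is a constant of modulus $\Lambda^k$. By induction, its arguments on adjacent intervals differ by at most $2\vartheta$. Also, $\gamma_{k+1}=\gamma_k$ on the grid and $|\gamma_{k+1}-\gamma_k|\leq C\vartheta(\Lambda/4)^k$. Hence $\gamma_k$ converges uniformly to a curve $\gamma$ with $\gamma(t+1)=\gamma(t)+1$. For each $t$ and each $r\in(4^{-k-1},4^{-k}]$, this curve differs on $[t-r,t+r]$ by at most $C\vartheta|a|r$ from an affine function of slope $a$, where $|a|=\Lambda^k\approx r^{-\beta}$. For $k=0$ that function is the identity.

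\emph{Step 2: The extension.} Let $\eta_r$ be an even mollifier supported in $[-r,r]$. Let $\chi$ be a smooth function equal to $1$ for $r\leq1/2$ and to $0$ for $r\geq1$. With $r=|p|$, set
\[
g(t,r)\coloneqq t+\chi(r)\big(\eta_r*\gamma(t)-t\big),\qquad F(t,p)\coloneqq\big(g+ip_1\partial_tg,\ p_2|\partial_tg|\big).
\]
Then $F=\id$ for $r\geq1$. Since mollification fixes affine functions, Step~1 gives, for $r\leq1$,
\[
|\partial_tg-a|+|\partial_rg|+r|D^2g|+r^2|D^3g|\leq C\vartheta|a| .
\]
So $DF$ is within $C\vartheta|a|$ of $|a|$ times a rotation, and $|D^2F|\leq C|a|/r$. We fix $\vartheta$ so small that $J_F\coloneqq\det DF$ satisfies
\begin{equation}\label{eq:F}
|DF|\leq Cr^{-\beta},\qquad J_F\approx r^{-3\beta},\qquad|DJ_F|\leq Cr^{-1-3\beta}\qquad\text{for }r\leq1 .
\end{equation}
Moreover, $F\to(\gamma(t),0)$ uniformly as $r\to0$. The image of $\{r=\varepsilon\}$ has area at most $C\varepsilon^{1-2\beta}$, so Stokes' theorem gives $\int_{\{r<1\}}(J_F-1)=0$.

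\emph{Step 3: The Jacobian.} In polar coordinates, let $\varsigma(t,\theta,r)\coloneqq\int_0^rJ_F\,\rho\,\d\rho$. By \eqref{eq:F}, this function is of class $C^1$ for $r>0$. For $r\leq1$ it satisfies
\[
\partial_r\varsigma\approx r^{1-3\beta},\qquad|\partial_t\varsigma|\leq Cr^{1-3\beta},\qquad|\partial_\theta\varsigma|\leq Cr^{2-3\beta}.
\]
For $r\geq1$ we have $\varsigma=r^2/2+e(t,\theta)$, where $e$ is of class $C^1$ and has mean value zero. Choose $R$ large and a smooth $\chi_1$, equal to $0$ for $r\leq2$ and to $1$ for $r\geq R-1$, with $|\chi_1'e|\leq1$. The equation $s=\varsigma-\chi_1(r)e$ defines a $C^1$ function $r(t,\theta,s)$. Set
\[
\Psi_0(t,\theta,s)\coloneqq F(t,r\cos\theta,r\sin\theta).
\]
Then $\Psi_0=\id$ for $|p|\geq R-1$. Its Jacobian is $1$ for $r\leq2$ and $r/(r-\chi_1'e)$ for $r\geq2$. Thus $\det D\Psi_0$ is positive and of class $C^1$, and $\det D\Psi_0-1$ has integral zero and compact support in $\{0<|p|<R\}$. By Moser's theorem in the form \cite[Theorem~10.11]{cdk}, there is a $C^1$ diffeomorphism $\phi$, equal to the identity outside a compact subset of this region, with $\det D\phi=\det D\Psi_0$. We define $\Psi\coloneqq\Psi_0\circ\phi^{-1}$.

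\emph{Step 4: Conclusion.} For small $s$ we have $\Psi=\Psi_0$, together with $\partial_sr\approx r^{3\beta-1}$, $|\partial_tr|\leq C$, and $|\partial_\theta r|\leq Cr$. Therefore
\[
|\partial_s\Psi|\leq Cr^{2\beta-1},\qquad|\partial_t\Psi|\leq Cr^{-\beta},\qquad|\partial_\theta\Psi|\leq Cr^{1-\beta},
\]
which proves (iii). Since $\d s\approx r^{1-3\beta}\d r$, the Dirichlet integral near $\{s=0\}$ is at most
\[
C\int_0^1\big(r^{\beta-1}+r^{1-5\beta}\big)\,\d r<+\infty .
\]
This is where $\beta>0$ is needed, and it proves (ii).

Finally, the set $\Gamma\coloneqq\gamma(\T)\times\{0\}$ is compact and contained in $\{p_2=0\}$. It is therefore null and has a connected complement. Over this complement, $\Psi$ is a proper local diffeomorphism, hence a covering. The covering has one sheet, since $\Psi=\id$ far away. This proves (i).
\end{proof}

\section{Opening of a point into a segment}\label{sec:ab}

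The map is axially symmetric. We define it by a generating function, so that it preserves volume automatically.

\begin{proof}[Proof of Lemma~\ref{lem:string}]
We construct $\Phi_\delta$ on $\{x_3\geq0\}$ so that it maps the plane $\{x_3=0\}$ to itself, and we extend it by reflection.

\emph{Step 1: The generating function.} For $z\geq0$, let $a(z),h(z)\geq0$ solve
\[
h-a=1-z,\qquad ah=\delta^2z^3 .
\]
Then $W\coloneqq a+h=((1-z)^2+4\delta^2z^3)^{1/2}$ satisfies $W\approx\delta+|1-z|$ on $[0,4]$. Differentiating, we find on $(0,4]$
\begin{equation}\label{eq:ah}
a'=h'+1=\frac{a+3\delta^2z^2}{W}\in(0,C],\qquad|h''|=\frac{|6\delta^2z-2a'h'|}{W}\leq\frac C\delta .
\end{equation}
On $[2,4]$, the function $h=\delta^2z^3/a$ and its derivatives are $O(\delta^2)$.

Let $\chi$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,+\infty)$. Let $K$ be a large constant. For $Q,z\geq0$, not both zero, set $\varrho\coloneqq(z^3+Q)^{1/3}$ and
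\begin{gather*}
\Gamma(Q,z)\coloneqq Qz+\tfrac32\,\chi(z/2)\,\chi(Q/K)\,z\,h(z)\,(\varrho^2-z^2),\\
F\coloneqq\partial_Q\Gamma,\qquad q\coloneqq\partial_z\Gamma,\qquad j\coloneqq\partial_zF=\partial_Qq .
\end{gather*}
Note that $q=0$ for $Q=0$ and $F=0$ for $z=0$. Outside $[0,2K]\times[0,4]$ we have $q=Q$ and $F=z$. Let $d\coloneqq(\delta^2Q+(F-1)^2)^{1/2}$. In Steps~2 and~3 we show that, on this rectangle,
\begin{gather}
j>0,\qquad q\approx Qj,\qquad\delta|\partial_zq|\leq C\sqrt q,\label{eq:b1}\\
Q|\partial_QF|\leq Cd,\qquad\delta^2Qj^3\leq Cd^2,\qquad\iint\Big(\frac{\delta^2}{d^2}+Q|\partial_QF|^2+j^3\Big)\,\d Q\,\d z\leq C.\label{eq:b2}
\end{gather}

\emph{Step 2: The region $Q\leq K$, $z\leq2$.} Here
\[
F=z+\frac{hz}{\varrho},\qquad j=\Big(1-\frac z\varrho\Big)+\frac{a'z}{\varrho}+\frac{hQ}{\varrho^4},\qquad\frac{Q}{3\varrho^3}\leq1-\frac z\varrho\leq\frac Q{\varrho^3}.
\]
Thus $j>0$. Each of the three summands $f$ of $j$ satisfies $-f/3\leq Q\partial_Qf\leq f$, which gives $Qj/2\leq q\leq3Qj/2$. We also have $j\geq cQ/\varrho^4$, by the third summand if $z\leq1/2$ and by the first otherwise. Hence $\sqrt q\geq cQ/\varrho^2$. Next, by \eqref{eq:ah},
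\[
|\partial_zj|=\Big|\frac{h''z}{\varrho}+\frac{2h'Q}{\varrho^4}-\frac{4hz^2Q}{\varrho^7}\Big|\leq\frac C\delta+\frac{CQ}{\varrho^5}.
\]
Integrating in $Q$ gives $|\partial_zq|\leq CQ/\delta+CQ^2/\varrho^5\leq C\sqrt q/\delta$. This proves \eqref{eq:b1}.

Let $g\coloneqq h(1-z/\varrho)$, so that $F-1=a-g$. Since $ag=\delta^2z^3(1-z/\varrho)\leq\delta^2Q$, we have $a+g\leq2d$. Moreover,
\[
Q|\partial_QF|=\frac{hzQ}{3\varrho^4}\leq g,\qquad j\leq C+\frac{3g}{\varrho},\qquad Qj^3\leq C(Q+g^3).
\]
As $g$ is bounded, the first two bounds in \eqref{eq:b2} follow. For $Q\geq z^3$ we have $g\geq ch$, so $d\geq cW\geq c\delta$. On the remaining interval,
\[
\int_0^{z^3}\frac{\delta^2}{d^2}\,\d Q\leq C\int_0^\infty\frac{\delta^2\,\d Q}{(a+hQ/z^3)^2}=C\,\frac{\delta^2z^3}{ah}=C .
\]
Finally, $j^3\leq C/(z^3+Q)$ is integrable. Also $Q|\partial_QF|^2\leq Cz^2Q/\varrho^8$, whose integral over $Q\in(0,+\infty)$ is finite and independent of $z$. This proves \eqref{eq:b2}.

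\emph{Step 3: The rest of the rectangle.} Here $\varrho\geq1$. For $Q\geq K$, the quantities $|j-1|$, $|q/Q-1|$, and $|F-z|/h$ are at most $CK^{-1/3}$, with $C$ independent of $K$ and $\delta$. We fix $K$ so that they are at most $1/2$. For $z\geq2$, the quantities $|j-1|$, $|q/Q-1|$, and $|F-z|$ are $O(\delta^2)$. In both cases $|\partial_zq|\leq CQ/\delta$ and $|\partial_QF|\leq Ch$.

Furthermore, $d\geq cW$. This is clear for $z\geq2$. For $Q\geq K$ it follows from $d\geq\delta$ and
\[
d\geq|z-1|-h/2\geq|z-1|/2-8\delta .
\]
Since $W\geq h$ and $W\geq c\delta$, we obtain \eqref{eq:b1} and \eqref{eq:b2}.

\emph{Step 4: The map.} Define $\Phi_\delta$ by
\[
x=\big(\delta\sqrt{q}\,e^{i\theta},z\big)\ \longmapsto\ \xi=\big(\delta\sqrt Q\,e^{i\theta},F\big).
\]
Since $j>0$, the map $(Q,z)\mapsto(q,z)$ is a diffeomorphism of the closed quadrant without its corner. The map $(Q,z)\mapsto(Q,F)$ is a diffeomorphism of the same set onto the closed quadrant without $\{0\}\times[0,1]$, because $F(0,0^+)=1$. So $\Phi_\delta$ is a diffeomorphism from $\{x_3\geq0\}\setminus\{0\}$ onto $\{x_3\geq0\}\setminus[0,e_3]$, and it is the identity where required. It preserves volume, because $\d q\wedge\d z=j\,\d Q\wedge\d z=\d Q\wedge\d F$.

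We have $\d x=\frac12\delta^2j\,\d Q\,\d\theta\,\d z$. The radial, angular, and vertical derivatives in $x$ are
\[
\frac{2\sqrt q}{\delta j}\,\partial_Q,\qquad\frac1{\delta\sqrt q}\,\partial_\theta,\qquad\partial_z-\frac{\partial_zq}{j}\,\partial_Q .
\]
By \eqref{eq:b1}, every function $f$ on the cylinder $\{Q\leq2K,\ z\leq4\}$ therefore satisfies
\[
\int|D_xf|^2\,\d x\leq C\iiint\Big(\frac{|Q\partial_Qf|^2+|\partial_\theta f|^2}{Q}+\delta^2j\,|\partial_zf|^2\Big)\,\d Q\,\d\theta\,\d z .
\]
For $f=\xi$, the integrand is at most $C(\delta^2+Q|\partial_QF|^2+\delta^2j^3)$. For $f=(\xi-e_3)/d$, we have $|D_\xi f|\leq C/d$ and $|\partial_{\xi_3}f|=\delta\sqrt Q/d^2$. By the first two bounds in \eqref{eq:b2}, the integrand is then at most $C\delta^2/d^2$. In both cases the third bound concludes. The direction seen from $-e_3$ is controlled by $|D\Phi_\delta|$, since $|\xi+e_3|\geq1$. Outside the cylinder, $\Phi_\delta=\id$ and the estimate is immediate.
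\end{proof}

\begin{thebibliography}{99}

\bibitem{afp} L. Ambrosio, N. Fusco, D. Pallara, \emph{Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.

\bibitem{ball77} J. M. Ball, Convexity conditions and existence theorems in nonlinear elasticity, \emph{Arch. Ration. Mech. Anal.} 63 (1977).

\bibitem{ball82} J. M. Ball, Discontinuous equilibrium solutions and cavitation in nonlinear elasticity, \emph{Philos. Trans. Roy. Soc. London Ser. A} 306 (1982).

\bibitem{ballmurat} J. M. Ball, F. Murat, $W^{1,p}$-quasiconvexity and variational problems for multiple integrals, \emph{J. Funct. Anal.} 58 (1984).

\bibitem{banyaga} A. Banyaga, Formes-volume sur les vari\'et\'es \`a bord, \emph{Enseign. Math.} 20 (1974).

\bibitem{bhmr23} M. Barchiesi, D. Henao, C. Mora-Corral, R. Rodiac, Harmonic dipoles and the relaxation of the neo-Hookean energy in 3D elasticity, \emph{Arch. Ration. Mech. Anal.} 247 (2023).

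\bibitem{bhmr24} M. Barchiesi, D. Henao, C. Mora-Corral, R. Rodiac, A relaxation approach to the minimisation of the neo-Hookean energy in 3D, \emph{SIAM J. Math. Anal.} 56 (2024).

\bibitem{bhmr26} M. Barchiesi, D. Henao, C. Mora-Corral, R. Rodiac, A Lavrentiev phenomenon in the neo-Hookean model, arXiv:2603.22873.

\bibitem{ba} A. Beurling, L. Ahlfors, The boundary correspondence under quasiconformal mappings, \emph{Acta Math.} 96 (1956).

\bibitem{bhz} O. Bouchala, S. Hencl, Z. Zhu, Weak limits of Sobolev homeomorphisms are one to one, arXiv:2409.01260.

\bibitem{bl} M. Bresciani, G. Lazzaroni, On the quasi-static growth of cavities in incompressible elastomers, arXiv preprint, November 2026.

\bibitem{bcl} H. Brezis, J.-M. Coron, E. H. Lieb, Harmonic maps with defects, \emph{Comm. Math. Phys.} 107 (1986).

\bibitem{cdh} D. Campbell, A. Dole\v{z}alov\'a, S. Hencl, Mission $p<n-1$: possible -- nonlinear elasticity beyond conventional limits, arXiv:2506.07543.

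\bibitem{cdl} S. Conti, C. De Lellis, Some remarks on the theory of elasticity for compressible Neohookean materials, \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci. (5)} 2 (2003).

\bibitem{cdk} G. Csat\'o, B. Dacorogna, O. Kneuss, \emph{The pullback equation for differential forms}, Birkh\"auser, 2012.

\bibitem{dpp} G. De Philippis, A. Pratelli, The closure of planar diffeomorphisms in Sobolev spaces, \emph{Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire} 37 (2020).

\bibitem{dhm} A. Dole\v{z}alov\'a, S. Hencl, J. Mal\'y, Weak limit of homeomorphisms in $W^{1,n-1}$ and (INV) condition, \emph{Arch. Ration. Mech. Anal.} 247 (2023).

\bibitem{dhmo} A. Dole\v{z}alov\'a, S. Hencl, A. Molchanova, Weak limit of homeomorphisms in $W^{1,n-1}$: invertibility and lower semicontinuity of energy, \emph{ESAIM Control Optim. Calc. Var.} 30 (2024).

\bibitem{eg} L. C. Evans, R. F. Gariepy, \emph{Measure theory and fine properties of functions}, CRC Press, 1992.

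\bibitem{hmc10} D. Henao, C. Mora-Corral, Invertibility and weak continuity of the determinant for the modelling of cavitation and fracture in nonlinear elasticity, \emph{Arch. Ration. Mech. Anal.} 197 (2010).

\bibitem{hmc12} D. Henao, C. Mora-Corral, Lusin's condition and the distributional determinant for deformations with finite energy, \emph{Adv. Calc. Var.} 5 (2012).

\bibitem{hm} S. Hencl, J. Mal\'y, Jacobians of Sobolev homeomorphisms, \emph{Calc. Var. Partial Differential Equations} 38 (2010).

\bibitem{ho} S. Hencl, J. Onninen, Jacobian of weak limits of Sobolev homeomorphisms, \emph{Adv. Calc. Var.} 11 (2018).

\bibitem{kal} P. Kalayanamit, Sobolev regularity of the inverse for minimizers of the neo-Hookean energy satisfying condition INV, arXiv:2405.12156.

\bibitem{ko} I. Kangasniemi, J. Onninen, Fibers of monotone maps of finite distortion, arXiv:2201.03995.

\bibitem{mr} A. Mielke, T. Roub\'{\i}\v{c}ek, \emph{Rate-independent systems. Theory and application}, Springer, 2015.

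\bibitem{mc} C. Mora-Corral, Quasistatic evolution of cavities in nonlinear elasticity, \emph{SIAM J. Math. Anal.} 46 (2014).

\bibitem{moser} J. Moser, On the volume elements on a manifold, \emph{Trans. Amer. Math. Soc.} 120 (1965).

\bibitem{ms} S. M\"uller, S. J. Spector, An existence theory for nonlinear elasticity that allows for cavitation, \emph{Arch. Ration. Mech. Anal.} 131 (1995).

\bibitem{smale} S. Smale, Diffeomorphisms of the 2-sphere, \emph{Proc. Amer. Math. Soc.} 10 (1959).

\end{thebibliography}

\end{document}
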